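# The Vlasov–Poisson limit of the three-dimensional Schrödinger–Poisson equation for pure states

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the three-dimensional Vlasov–Poisson equation from the Schrödinger–Poisson equation for a single wave function. The Coulomb potential has either sign and no cutoff, and the time interval is arbitrary. The main hypothesis is that the initial Husimi function is bounded after averaging at a scale ε^{1/2−η}. No randomness and no WKB structure are assumed. We also prove that the limit fails for general pure states, even when the energy converges, and that the averaging scale cannot be raised above ε^{1/3}.

## 1. Introduction

Fix $\sigma=\pm1$. On $\mathbb R^3$ consider
$$i\varepsilon\partial_t\psi=-\tfrac{\varepsilon^2}{2}\Delta\psi+\sigma(|x|^{-1}*|\psi|^2)\psi,\qquad \|\psi\|_2=1,\tag{SP}$$
and its formal limit
$$\partial_tf+\xi\cdot\nabla_xf+E\cdot\nabla_\xi f=0,\qquad E=\mathcal K*\rho_f,\quad \mathcal K(x)=\sigma x/|x|^3,\quad \rho_f=\textstyle\int f\,d\xi .\tag{VP}$$

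### Previous results

Lions–Paul [LP] and Markowich–Mauser [MM] proved the limit for *mixed* states $\gamma$ with $\operatorname{Tr}\gamma^2\lesssim\varepsilon^3$. Such states have rank at least $c\varepsilon^{-3}$. The quantitative theorems of Lafleche [L], Lafleche–Saffirio [LS] and Chong–Lafleche–Saffirio [CLS] also exclude pure states. They require semiclassical Schatten bounds, or closeness in a Schatten norm to the quantization of a smooth function.

The pure-state problem was left open by these works; see [M]. Zhang–Zheng–Mauser [ZZM] treated dimension one. In dimension three the limit is known for monokinetic data before caustics form [Z, AC, GP]. Baradat–Ertzbischoff–Han-Kwan [BEH] recently treated multiphase mixed states. Cao–Carles [CC] propagated one or two wave packets when the Coulomb coupling is at most $\varepsilon^{3/2}$.

Widrow and Kaiser [WK] proposed that a single solution of (SP), such as a superposition of many wave packets, reproduces a general solution of (VP). This correspondence is used in cosmology [Mo]. To my knowledge it has not been proved in three dimensions for any smooth phase-space density.

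### New results

The Husimi function of $\psi$ is the probability density
$$Q[\psi](x,\xi)=(2\pi\varepsilon)^{-3}\Big|\int(\pi\varepsilon)^{-3/4}e^{-|x'-x|^2/2\varepsilon-i\xi\cdot x'/\varepsilon}\psi(x')\,dx'\Big|^2 .$$
Let $d$ be the bounded Lipschitz distance between measures. Call a solution of (VP) *regular* on $[0,T]$ if $E$ is continuous and bounded in $W^{2,\infty}_x$, and $f(t)$ is the push-forward of a probability density $f_0$ by the flow of $E$. Every probability density $f_0\in C_c^\infty$ generates a solution that is regular for all $T$ [P].

**Theorem 1.** *For every $\beta>0$ there is $\eta\in(0,1/4)$ with the following property. Let $f$ be regular on $[0,T]$. Let $\psi^\varepsilon$ solve (SP), and assume that $Q_0=Q[\psi^\varepsilon(0)]$ satisfies, uniformly in $\varepsilon$:*

* **(H1)** *$\int\langle\xi\rangle^mQ_0\le C_m$ for every $m$;*
* **(H2)** *$d(Q_0,f_0)\le C\varepsilon^\beta$;*
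* **(H3)** *the average of $Q_0$ over the ball of radius $\varepsilon^{1/2-\eta}$ about any $(x,\xi)$ is at most $C\langle\xi\rangle^{-4}$.*

*Then*
$$\sup_{0\le t\le T}d\big(Q[\psi^\varepsilon(t)],f(t)\big)\le C'\varepsilon^{\min(\beta,\,10^{-3})/5}.$$

**Superpositions of wave packets.** Let $f_0\in C_c^\infty$, $\beta=1/4$ and $h=\varepsilon^{1/2-\eta}$. Let the $a_j$ be $L^2$-normalized profiles in a bounded subset of $\mathcal S$, with arbitrary phases. Normalize
$$\sum_{(x_j,\xi_j)\in h\mathbb Z^6}h^3f_0(x_j,\xi_j)^{1/2}\,\varepsilon^{-3/4}a_j\Big(\frac{x-x_j}{\sqrt\varepsilon}\Big)e^{i\xi_j\cdot(x-x_j)/\varepsilon}.$$
Up to $O(\varepsilon^\infty)$, the packets occupy disjoint phase-space cubes of side $h$, so (H1)–(H3) hold. Hence every smooth compactly supported solution of (VP) is, for all times, a limit of such pure states.

The proof also applies verbatim to $\ell^2$-valued $\psi$, that is, to density matrices of any rank.

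**Theorem 2.** *There are a sequence $\varepsilon\to0$, data satisfying (H1), and a Schwartz probability density $f_0$ with $d(Q_0,f_0)\to0$, for which the following holds. The functions $Q[\psi^\varepsilon(t)]$ converge in $\mathcal D'((0,\infty)\times\mathbb R^6)$ to a limit that does not have $f_0$ as its trace at $t=0$. In particular, the limit is not a weakly continuous solution of (VP) with datum $f_0$. One can also arrange either of the following:*

*(a) the initial kinetic and Coulomb energies converge to those of $f_0$;*

*(b) (H2) holds, and (H3) holds with radius $\varepsilon^\kappa$ for every $\kappa\in(0,1/3)$.*

The optimal averaging scale is not determined here. Monokinetic data after caustics violate (H3), and that problem remains open.

### Outline

A pure state can focus down to scale $\varepsilon$, so its density cannot be bounded pointwise. We show instead that small-scale structure disturbs few classical rays. Sections 3, 5 and 6 bound the Husimi function by a small power of $1/\varepsilon$. They do so by interpolating a weighted $L^2$ estimate, which has a gain, with a borderline resonance estimate. Velocity averaging then confines focusing to a small space-time set (§7). Most rays through any given point avoid that set (§8), and along those rays the resonance estimate improves (§9).

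We use three published estimates.

* **Fujiwara [F].** If $|\partial_x^\alpha W(t,x)|\le C_\alpha$ for $|\alpha|\ge2$, the propagator of $-\frac12\Delta+W$ has $L^1\to L^\infty$ norm at most $C|t-s|^{-3/2}$ for $|t-s|\le c$. Here $c,C$ depend only on the $C_\alpha$.
* **DiPerna–Lions [DL].** If $F,G_0,G_1\in L^2(\mathbb R^7)$, $F$ is supported in a unit ball in $\xi$, and $(\partial_t+\xi\cdot\nabla_x)F=G_0+\operatorname{div}_\xi G_1$, then $\|\int F\,d\xi\|_{L^2_tH^{1/4}_x}\lesssim\|F\|_2+\|G_0\|_2+\|G_1\|_2$.
* **Hayashi–Naumkin [HN].** For $\varepsilon=1$ and datum $\delta a$, with $a\in\mathcal S$ and $\delta$ small, the solution satisfies $\|u(t)\|_\infty\lesssim\delta\langle t\rangle^{-3/2}$. This is used only for Theorem 2.

I also borrow Kato's smooth perturbation method [K], the dyadic decomposition of [CK], wave packet methods as in [T], the $\sqrt{\log}$ Gronwall argument of [LaP], and maximal functions along trajectories [CD].

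## 2. The bootstrap

### Rescaling

Put $R=\varepsilon^{-1/2}$, $u(t,y)=\psi(t,y/R)$ and $\rho=|u|^2$. Then
$$i\partial_tu=(-\tfrac12\Delta+V)u,\qquad V=\sigma|y|^{-1}*\rho,\qquad \|u\|^2=R^3.$$
Unlabelled norms are $L^2$ norms. By (H1) and the standard Cauchy theory, $u\in C_tH^m$ for all $m$.

For $r\ge1$ let
$$g_r(y)=\pi^{-3/4}r^{3/2}e^{-r^2|y|^2/2},\qquad \mathcal T_rv(y,k)=\mathcal F\big(g_r(\cdot-y)v\big)(k),\qquad \mathcal T=\mathcal T_1,$$
where $\mathcal F$ is the unitary Fourier transform. Each $\mathcal T_r$ is an isometry, and $\int|\mathcal T_rv|^2dk=g_r^2*|v|^2$. The kernel of $\mathcal T_r\mathcal T^*$ is
$$O\big(r^{-3/2}e^{-c|y-y'|^2-c|k-k'|^2/r^2}\big).\tag{2.1}$$
We have $Q[\psi](x,\xi)=R^3|\mathcal Tu(Rx,R\xi)|^2$. We call $(x,\xi)=(y,k)/R$ the *macroscopic* variables.

### Parameters

Put $b=\frac15\min(2\beta,1/500)$ and
$$\lambda=R^{c_0},\qquad \Theta=\lambda^{1/20},\qquad M=\Theta^{1/20},\qquad L=R^{4\eta}.$$
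In the expressions $\lambda^C$ and $L^C$, the exponent $C$ is always an absolute constant, and only finitely many such exponents occur. We make the following choices in order:

1. $c_0$ is so small that every $\lambda^C\le R^{b/10^5}$;
2. $q>2$ is so large that $R^{6/q}\le\Theta^{1/2}$;
3. $\eta$ is so small that every $L^C\le M^{1/(20q)}$.

Constants in $\lesssim$ are independent of $R$, which is assumed large. We write $a\preceq a'$ for $a\lesssim L^Ca'$. *Negligible* means $O(R^{-m})$ for every $m$. Finally, let
$$A=(\log R)^{1/4},\qquad \nu=(\log R)^{3/4},\qquad \Lambda=e^{(\log R)^{4/5}}.$$
For any fixed $j$ we have $\nu^je^{j\nu}\ll\Lambda$ and $\Lambda^j\ll L$. In the variables $(y,k)$, the radius in (H3) is $L^{1/2}$.

### Bootstrap assumptions

Let $p=-i\nabla$. Let $\chi$ be smooth and radial, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Set
$$V_0=\chi(Lp)V,\qquad H_0=-\tfrac12\Delta+V_0,\qquad \Pi=\chi(p/RL).$$
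Let $U(t,s)$ and $\Phi(t,s)$ be the quantum and classical flows of $H_0$. Put $u^0(t)=U(t,0)u(0)$ and $w=u-u^0$.

Assume that for all $t\le T'\le T$ and all $y$,
$$\int_{B(y,L)}\rho\le AL^3,\tag{B1}$$
$$\|\nabla u\|_{L^2(B(y,1))}\le L^3R,\tag{B2}$$
$$\|\mathcal Tu\|_\infty\le\Theta R^{-3/2},\tag{B3}$$
$$\|w\|_{L^2(B(y,1))}\le\lambda^{-1/3}.\tag{B4}$$
At $t=0$ these hold with room to spare, by (H1), (H3) and (2.1). In particular $\|\mathcal Tu(0)\|_\infty\preceq R^{-3/2}$. We will improve each bound by a factor $2$, for $R$ large independently of $T'$. By continuity they then hold on $[0,T]$.

The kernel of $\rho\mapsto\nabla^jV_0$ is $O((L+|y|)^{-1-j})$. So (B1) and conservation of mass give
$$|\nabla V_0|\lesssim A^{2/3}R,\qquad|\nabla^jV_0|\lesssim\nu^2\quad(j\ge2).\tag{2.2}$$
Gronwall's lemma for $\nu|\delta y|+|\delta k|$ shows that $\Phi(t,s)$ is $\Lambda$-Lipschitz.

### Splitting the potential

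Let $K_N(y)=Ne^{-N^2|y|^2}$. Then
$$|y|^{-1}=\tfrac2{\sqrt\pi}\int_0^\infty K_N\,\frac{dN}N,\qquad |y|^{-2}=2\int_0^\infty K_N\,dN .$$
For $N\ge1$ write
$$V-V_0=V_{<N}+V_{>N},\qquad V_{>N}=\tfrac{2\sigma}{\sqrt\pi}\int_N^\infty K_{N'}*\rho\,\frac{dN'}{N'}.$$
The Fourier multipliers taking $\rho$ to $V_{<N}$ and $V_{>N}$ are
$$4\pi\sigma\frac{e^{-|\zeta|^2/4N^2}-\chi(L\zeta)}{|\zeta|^2},\qquad 4\pi\sigma\frac{1-e^{-|\zeta|^2/4N^2}}{|\zeta|^2}.\tag{2.3}$$
Their derivatives of order at most four are $\preceq\langle\zeta\rangle^{-2}$. For the first multiplier there is an extra factor $e^{-|\zeta|^2/8N^2}$. Hence (B1) gives
$$|\nabla^jV_{<N}|\preceq N^{j+1}\qquad(j\ge0),\tag{2.4}$$
with a power of $L$ independent of $j$.

## 3. Linear estimates

We write $U_P$ for the propagator of $H_0+P$.

**Lemma 3.** *(a) Let $W$ be real with $|\nabla^jW|\lesssim_jD^j$ for $j\ge1$, where $D\ge1$. Then*
$$|\mathcal TU_W(t,s)\mathcal T^*(z',z)|\lesssim_m\Lambda\big\langle(z'-\Phi(t,s)z)/D\big\rangle^{-m}.$$

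*(b) Let $N\ge1$, $N^{-2}\le\tau=|t-s|\le c/\nu$ and $(y_t,k_t)=\Phi(t,s)z$. Then*
$$|\mathcal T_NU(t,s)\mathcal T_N^*(z',z)|\lesssim(N^2\tau)^{-5/4}\Big\langle\frac{|y'-y_t|}{N\tau}+\frac{|k'-k_t|}N\Big\rangle^{-8}.$$

*Proof.* Evolve the Gaussian centred at $z$, and translate and boost it to the frame of the trajectory $(y_t,k_t)$. Up to a scalar phase, the result $v$ solves $i\partial_tv=(-\frac12\Delta+\tilde V)v$, where
$$\tilde V(x)=V_0(y_t+x)-V_0(y_t)-x\cdot\nabla V_0(y_t)+W(y_t+x).\tag{3.1}$$
We have $|\nabla\tilde V|\lesssim\nu^2|x|+D$, and $|\nabla^j\tilde V|\lesssim\nu^2+D^j$ for $j\ge2$. Let $a_2\ge D$ and $a_1a_2\ge1$, and put
$$\mathcal N=\sum_{|\alpha|+|\alpha'|\le m}\|(x/a_1)^\alpha(\partial/a_2)^{\alpha'}v\|.$$
Commuting with the equation gives $|\dot{\mathcal N}|\lesssim(1+a_2/a_1+\nu^2a_1/a_2)\mathcal N$.

For (a), take $a_1=D$ and $a_2=\nu D$, and pair $v$ with a Gaussian.

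For (b), take $a_1=N\tau$ and $a_2=N$. Then $\mathcal N\lesssim1$ for a time $\tau$, so the kernel decays like any power of the bracket. Fujiwara's estimate, after rescaling time by $\nu$ and space by $\sqrt\nu$, bounds the kernel by $C(N^2\tau)^{-3/2}$. A weighted geometric mean of the two bounds gives (b). ∎

Taking $W=0$ and $D=1$ in (a), we get
$$\|\mathcal TU(t,s)v\|_\infty\preceq\|\mathcal Tv\|_\infty,\qquad \|\mathcal Tu^0\|_\infty\preceq R^{-3/2}.\tag{3.2}$$

### Smoothing

Let $W(t,y)\ge0$ be a weight and $S$ a unitary propagator. Define $[W]_S$ as the least constant such that, for all intervals $J\subset[0,T']$,
$$\int_J\|W^{1/2}S(t,s)v\|^2dt\le[W]_S\,|J|^{1/4}\|v\|^2.$$
This quantity is subadditive in $W$. It also controls retarded integrals:
$$\Big\|W_1^{1/2}\int_{J\ni s<t}S(t,s)W_2^{1/2}F(s)\,ds\Big\|_{L^2(J\times\mathbb R^3)}\lesssim\big([W_1]_S[W_2]_S\big)^{1/2}|J|^{1/4}\|F\|_{L^2(J\times\mathbb R^3)}.\tag{3.3}$$
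To see this, split $\{s<t\}$ into dyadic squares. The squares of side $2^{-j}|J|$ have disjoint projections. By duality, together they contribute at most $2^{-j/4}$ times the right side. Sum over $j$.

**Lemma 4.** *If $\mu\ge0$ and $\sup_{t,y}\int_{B(y,1)}\mu(t)\preceq1$, then $[K_N*\mu]_U\preceq N^{-1/22}$ for $N\ge1$.*

*Proof.* We have $\int(K_N*\mu)|v|^2=cN^{-2}\|\mu^{1/2}\mathcal T_Nv\|^2$. Put $S(t)=N^{-1}\mu(t)^{1/2}\mathcal T_NU(t,0)$. Trivially $\|S(t)\|^2\preceq N$. Combining this with Lemma 3(b) and Schur's test, for $\tau=|t-s|\le c/\nu$ we get
$$\|S(t)S(s)^*\|\preceq N\langle N^2\tau\rangle^{-5/4}\langle N\tau\rangle^3.$$
The integral of the right side over $\tau\le\tau_0=c\nu^{-1}N^{-10/11}$ is
$$\lesssim N^{-1}+N^{3/2}\tau_0^{11/4}\lesssim N^{-1}.$$
Apply the $TT^*$ argument on intervals of length $\tau_0$ and sum:
$$\int_J\|S(t)v\|^2dt\preceq\min\big(N|J|,\;N^{-1}+N^{-1/11}|J|\big)\|v\|^2.$$
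The minimum is both $\lesssim|J|^{1/2}$ and $\lesssim N^{-1/11}$. Take the geometric mean. ∎

In particular, $|V_{>N}|$ and all its translates satisfy $[\,\cdot\,]_U\preceq N^{-1/22}$.

Say that $W$ *dominates* a bounded self-adjoint operator $P(t)$ if $|\langle Pv,v'\rangle|\le\|W^{1/2}v\|\|W^{1/2}v'\|$. Call $P$ *tame* if it is dominated by some $W$ with $[W]_U\preceq1$. Since $|V_{<1}|\preceq1$, the potentials $V-V_0$ and $V_{<N}$ are tame. The operator $\Pi$ is convolution with a function of bounded $L^1$ norm. So $\Pi V_{>N}\Pi$ is dominated by a constant times an average of translates of $|V_{>N}|$.

**Lemma 5.** *Let $P,P'$ be tame. Then $[W]_{U_P}\preceq[W]_U$ for every $W$. If $W$ dominates $P-P'$, then*
$$\|U_P(t,s)-U_{P'}(t,s)\|_{L^2\to L^2}\preceq[W]_U|t-s|^{1/4}.$$

*Proof.* Let $W_0$ dominate $P$. Then $Pv=W_0^{1/2}F$ with $\|F\|\le\|W_0^{1/2}v\|$. On intervals of length $L^{-C}$, Duhamel's formula and (3.3) bound $\|W_0^{1/2}U_Pv\|_{L^2_{t,y}}$ by absorption. A second use of (3.3) bounds $\|W^{1/2}U_Pv\|_{L^2_{t,y}}$. Sum over the intervals. The last claim follows from Duhamel's formula and Cauchy–Schwarz. ∎

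### High frequencies

**Lemma 6.** *Let $P_K=1-\chi(p/K)$. For every $j$, we have $\|P_Ku(t)\|\lesssim_jR^{3/2}(AR/K)^j$.*

*Proof.* Let $\mathcal W=|y|^{-2}*\rho=2\int_0^\infty K_N*\rho\,dN$. The part $N\le1$ is $\lesssim AR$ pointwise. By Hardy's inequality, the part $N\ge R$ satisfies
$$(|y|^{-2}e^{-R^2|y|^2})*\rho\lesssim R\,K_{R/2}*(\rho+R^{-2}|\nabla u|^2).$$
By (B2) and Lemma 4, the whole part $N\ge1$ has $[\,\cdot\,]_U\preceq R^{21/22}$. Lemma 5 now gives $[\mathcal W(\cdot+h)]_{U_{V-V_0}}\lesssim\Gamma:=AR$, uniformly in $h$. Define
$$m(K)=\|P_Ku\|_{L^\infty_tL^2}+\Gamma^{-1/2}\sup_h\|\mathcal W(\cdot+h)^{1/2}P_Ku\|_{L^2_{t,y}},$$
so that $m(K)\lesssim R^{3/2}$.

The equation for $P_Ku$ has the source $[P_K,V]u$, which is trilinear in $u$. It vanishes if all three factors are replaced by $u_<=\chi(10p/K)u$. So it is a sum of three terms. Each has one factor $P_{K/10}u$ and two factors from $\{u,u_<\}$.

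Write $V(x)-V(x-h)=\int_0^1h\cdot\nabla V(x-\theta h)\,d\theta$. Each term is then bounded by $CK^{-1}$ times an average over $h,\theta$ of
$$(|y|^{-2}*|u_2|^2)^{1/2}(x-\theta h)\cdot\big[(|y|^{-2}*|u_1|^2)^{1/2}(x-\theta h)\,|u_3(x-h)|\big],$$
where we may take $u_2\in\{u,u_<\}$. The $L^2$ norm of the bracket is symmetric in $u_1,u_3$ up to translation. Also, $|y|^{-2}*|u_<|^2$ is bounded by a constant times an average of translates of $\mathcal W$. Duality and (3.3) therefore give
$$m(K)\lesssim\|P_Ku(0)\|+\Gamma K^{-1}m(K/10).$$
By (H1), $\|P_Ku(0)\|\lesssim_jR^{3/2}(R/K)^j$. Induction on $j$ finishes the proof. ∎

Thus the part of $u$ at frequencies above $RL^{1/2}$ is negligible in every $H^m$. With (B1), this gives $\|\nabla u\|_{L^2(B(y,1))}\lesssim A^{1/2}L^2R$. **This improves (B2).**

For §10 we note a simpler consequence of the same commutator bound. Any solution $v$ of the rescaled equation with $\int\||y|^{-2}*|v|^2\|_\infty dt\le\Gamma$ satisfies
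$$\sup_t\|v(t)\|_{H^m}\le C_{m,\Gamma}\|v(0)\|_{H^{m+1}}.\tag{3.4}$$

## 4. Convergence under the bootstrap assumptions

In macroscopic variables let $E_0(x)=-R^{-1}(\nabla V_0)(Rx)$. Let $Z^0_t$ and $Z_t$ be the flows of $E_0$ and $E$, with position components $X^0_t$ and $X_t$.

**Transport by $Z^0$.** Take $N=R^{1/22}$, $W=V_{<N}$ and $D=N^3$. Lemma 5 gives
$$\|u(t)-U_W(t,0)u(0)\|\preceq R^{-1/484}\|u\|.$$
Let $a$ be an $R^{-1}$-Lipschitz function of $(y,k)$, and let $S=\mathcal TU_W(t,0)\mathcal T^*$. By (2.4), Lemma 3(a) and Schur's test,
$$\|aS-S(a\circ\Phi(t,0))\|\lesssim\Lambda D^7/R=\Lambda R^{-1/22}.$$
Since $S$ is isometric on the range of $\mathcal T$, we obtain
$$d\big(Q[\psi(t)],(Z^0_t)_\#Q_0\big)\lesssim R^{-1/500}.\tag{4.1}$$

**Densities.** Let $Z'$ be either flow, and suppose its force is bounded by $F\ge1$. For $r\ge\ell:=L/R$ we claim that
$$Q_0\big(Z_t'^{-1}(B(x,r)\times\mathbb R^3)\big)\lesssim F^3r^3.\tag{4.2}$$
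By (H3), the left side is at most $C\int\langle\xi\rangle^{-4}$ over the $L^{1/2}/R$-neighbourhood of the set. That neighbourhood lies in $Z_t'^{-1}(B(x,2r)\times\mathbb R^3)$. The flow preserves volume and changes velocities by at most $TF$. This proves (4.2).

**Stability.** Let $\mathcal K_h=\chi(hp)\mathcal K$, so that $E_0=\mathcal K_\ell*|\psi|^2$. We have
$$|\nabla^j\mathcal K_h|\lesssim(h+|x|)^{-2-j},\qquad|\mathcal K-\mathcal K_h|\lesssim|x|^{-2}\langle x/h\rangle^{-2}.$$
Take $h=R^{-5b/4}$. By (B1), replacing the kernels of $E_0$ and $E$ by $\mathcal K_h$ costs $O(Ah)$. By (4.1) and (H2), replacing the densities by $(X^0_t)_\#Q_0$ and $(X_t)_\#Q_0$ then costs $O(h^{-3}R^{-5b})=O(h)$.

Let $\delta(t)=\|X^0_t-X_t\|_\infty$. We have
$$|\mathcal K_h(a)-\mathcal K_h(a')|\lesssim|a-a'|\big((h+|a|)^{-3}+(h+|a'|)^{-3}\big).$$
Together with (2.2) and (4.2), this yields
$$\|E_0-E\|_\infty\lesssim A^2(\log R)\,\delta+Ah=\nu^2\delta+Ah.$$
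Therefore $\delta(t)\lesssim\int_0^t(t-s)(\nu^2\delta(s)+Ah)\,ds$, and so $\delta\le\Lambda h$. We conclude that
$$\|E_0-E\|_\infty+\|Z^0_t-Z_t\|_\infty+d\big(Q[\psi(t)],f(t)\big)\lesssim R^{-b}.\tag{4.3}$$
This is the estimate of Theorem 1 on $[0,T']$.

In particular $|E_0|\lesssim1$. By Lemma 3(a), the mass of $\mathcal Tu^0(t)$ in a set is bounded, up to a negligible error, by the initial mass in the preimage of its $L$-neighbourhood. So (4.2) gives $\int_{B(y,L)}|u^0|^2\lesssim L^3$. **With (B4), this improves (B1).**

## 5. The resonance estimate

In this section $r\in\{1,\lambda\}$. Call a positive measure $\omega$ on $\mathbb R^6$ *admissible* if its mass is $\preceq1$ and its mass outside $\{|y|\le CL\}$ is negligible. The measure may change from line to line.

If $S$ is any of $V-V_0$, $V_{<M}$, $V_{>M}$ or $[\Pi,V_0]$, then
$$|\mathcal T_rSv|\le R\,\omega*|\mathcal T_rv|,\qquad|\mathcal T_r\Pi v|\le\omega*|\mathcal T_rv|,\tag{5.1}$$
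with $\omega$ admissible and independent of time.

Indeed, for a potential $W$ the kernel of $\mathcal T_rW\mathcal T_r^*$ is bounded by
$$Ce^{-r^2|y-y'|^2/4}\sup_{\bar y}\big|\mathcal F(g_r^2(\cdot-\bar y)W)(k-k')\big|.$$
For the three potentials, use (2.3), four integrations by parts and (B1). The supremum is then $\preceq\langle\cdot\rangle^{-2}*e^{-|\cdot|^2/8r^2}$, whose integral over $B(0,RL)$ is $\preceq r^3R$. Higher frequencies are negligible by Lemma 6. Finally, $\Pi$ is an average of translations by $h$. The commutator $[\Pi,V_0]$ is the same average with the smooth factors $V_0(x-h)-V_0(x)$, which are controlled by (2.2).

Let $I$ be an interval with $|I|\le1/(rR)$. For a wave $v$ define
$$c_v=e^{it|k|^2/2+i\int_0^tV_0(s,y)ds}\,\mathcal T_rv,\qquad v^\sharp=1_{|k|\le10RL}\Big(\sup_I|c_v|+\int_I|\partial_tc_v|\,dt\Big).$$

**Lemma 7.** *Let $i\partial_tv=(H_0+P)v$, where $P$ is $0$, $V-V_0$, $V_{<M}$ or $V_{<M}+\Pi V_{>M}\Pi$. Then*
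$$v^\sharp+(\Pi v)^\sharp\le\omega*\operatorname{avg}_I|\mathcal T_rv|$$
*with $\omega$ admissible. If $P=0$, the bound on $v^\sharp$ holds with $\omega\preceq_m\langle(ry,k/r)\rangle^{-m}$.*

*Proof.* Up to a phase, $\partial_tc_v$ is the sum of $\mathcal T_rPv$ and the transform of $v$ with the window
$$ik\cdot\nabla g_r-\tfrac12\Delta g_r+\big(V_0(y+\cdot)-V_0(y)\big)g_r.$$
Insert $v=\mathcal T_r^*\mathcal T_rv$. For $|k|\le10RL$, the latter transform is $\preceq rR\,\langle(ry,k/r)\rangle^{-m}*|\mathcal T_rv|$. The term $\mathcal T_rPv$ is covered by (5.1). Now use $\sup_I|c_v|\le\operatorname{avg}_I|c_v|+\int_I|\partial_tc_v|$. For $\Pi v$ the source is $(\Pi P+[\Pi,V_0])v$, and the same argument applies. ∎

For nonnegative functions supported in $|k|\le10RL$, set
$$\mathcal B_N(f_1,f_2,f_3,f_4)=N^{-2}\!\int\frac{e^{-|n|^2/4N^2}}{\langle n\cdot(k_1-k)\rangle}f_1(y,k_1)f_2(y,k_1-n)f_3(y,k-n)f_4(y,k)\,dk_1\,dn\,dk\,dy.$$
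For $N_0\ge r$ we claim that
$$\Big|\int_I\langle V_{>N_0}v,\phi\rangle dt\Big|\lesssim r^{-3}\int_{N_0}^\infty\mathcal B_N(u^\sharp,u^\sharp,v^\sharp,\phi^\sharp)\frac{dN}N+\text{tails},\tag{5.2}$$
where "tails" denotes the terms with some frequency above $10RL$. To prove this, insert
$$K_N(x-x')=c\,r^{-3}Ne^{-(N^2-r^2/2)|x-x'|^2}\int g_r^2(x-y)g_r^2(x'-y)\,dy$$
and apply Plancherel's theorem for each $y$. The phases containing $V_0(s,y)$ cancel. The remaining phase is $e^{-it\,n\cdot(k_1-k)}$, and one integration by parts in $t$ gives (5.2).

The tails will always be negligible relative to the norms in use. For the factors $u$ this follows from Lemma 6. The factors $v,\phi$ will be $u$ itself, or wave packets of frequency at most $2RL$, or of the form $\Pi\tilde v$. In the last case, $1_{|k|>10RL}|\mathcal T\Pi\tilde v|$ is bounded by the convolution of $|\mathcal T\tilde v|$ with a measure of negligible mass.

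Define
$$\|h\|_{\mathcal Y}^2=\sup_{\text{lines }l}\int\frac{R\,|h(k)|^2}{\operatorname{dist}(k,l)}dk,\qquad \mathcal M_Nf(y,k)=\Big(N^{-3}\!\int e^{-|n|^2/4N^2}f(y,k-n)^2dn\Big)^{1/2}.$$
The norm $\mathcal Y$ is translation invariant. Suppose $h$ is supported in $|k|\le10RL$. Splitting the integral at distance $\vartheta R$ from $l$ and optimizing in $\vartheta$ gives
$$\|h\|_{\mathcal Y}^2\preceq R^{3/2}\|h\|_\infty\|h\|_2.\tag{5.3}$$

**Lemma 8.**
$$\mathcal B_N(f_1,f_2,f_3,f_4)\preceq R^{-1}\int\|f_1(y,\cdot)\|_{\mathcal Y}\|f_2(y,\cdot)\|_{\mathcal Y}\,\mathcal M_Nf_3\;f_4\,dy\,dk.$$

*Proof.* Fix $(y,k)$ and translate so that $k=0$. On the supports we may replace $\langle\Omega\rangle^{-1}$ by $m(\Omega)=\langle\Omega\rangle^{-1}1_{|\Omega|\le R^3}$, which has $\|m\|_1\lesssim\log R$. Let
$$G(n)=\int m(n\cdot a)f_1(a)f_2(a-n)\,da.$$
By Cauchy–Schwarz,
$$G(n)^2\le\iint m(n\cdot a)\,m(n\cdot a'+|n|^2)\,f_1(a)^2f_2(a')^2\,da\,da'.$$
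Let $a'_\perp$ be the component of $a'$ orthogonal to $a$. We claim that
$$\int e^{-|n|^2/4N^2}m(n\cdot a)\,m(n\cdot a'+|n|^2)\,dn\lesssim\|m\|_1^2\frac N{|a||a'_\perp|}.$$
Fix the component of $n$ along $a$, and use polar coordinates about $-a'_\perp/2$ in the orthogonal plane. There $|n|\ge\frac12|a'_\perp||\sin\theta|$, so the angular integral of the Gaussian is $\lesssim N/|a'_\perp|$. The radial integral is at most $\|m\|_1$. The integral along $a$ is $\|m\|_1/|a|$. This proves the claim.

Now $|a'_\perp|=\operatorname{dist}(a',\mathbb Ra)$, and $|a|$ is at least the distance from $a$ to any fixed line through $0$. Hence
$$\int e^{-|n|^2/4N^2}G^2\,dn\preceq NR^{-2}\|f_1\|_{\mathcal Y}^2\|f_2\|_{\mathcal Y}^2.$$
Cauchy–Schwarz in $n$ finishes the proof. ∎

## 6. Improving the Husimi bound

Tile $\mathbb R^6$ by cubes of side $D=M^3$. For $1\le s\le\infty$, let $\|v\|_{X_s}$ be the $\ell^s$ norm of the $L^2$ norms of $\mathcal Tv$ on these cubes. Thus $X_2=L^2$.

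Convolution with a finite measure is bounded on $\ell^sL^2$, uniformly in $D$, and so is $\mathcal T\mathcal T^*$. The norms $X_s$ therefore obey the usual duality and interpolation rules. Moreover,
$$\|\mathcal Tv\|_\infty\lesssim\|v\|_{X_\infty}\le\|v\|_{X_s},\qquad\|\mathcal Tv\|_1\le D^3\|v\|_{X_1}.\tag{6.1}$$

Let $U'=U_{V_{<M}}$ and $U''=U_{V_{<M}+\Pi V_{>M}\Pi}$. By Lemma 6, $u(t)-U''(t,0)u(0)$ is negligible in $L^2$.

Each cube-to-cube block of $\mathcal TU'\mathcal T^*$ has norm at most $1$. By Lemma 3(a), each row and column has $\preceq1$ blocks, apart from a negligible summable remainder. So $\|U'\|_{X_s\to X_s}\preceq1$ for all $s$ and all pairs of times.

We will use the identity
$$U''(t_n,t_0)=U'(t_n,t_0)+\sum_{j<n}U'(t_n,t_{j+1})\,(U''-U')(t_{j+1},t_j)\,U''(t_j,t_0).\tag{6.2}$$
It shows that $\|U''\|\le2\sup\|U'\|$ whenever $\sup\|U'\|\cdot\sum_j\|(U''-U')(t_{j+1},t_j)\|\le\frac12$.

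**Step 1: very short intervals.** Let $I=[t_0,t_1]$ have length at most $R^{-1}L^{-C}$. By (5.1) and Duhamel's formula, $\|U''\|_{X_\infty\to X_\infty}\preceq1$ on $I$. We claim that
$$\|(U''-U')(t_1,t_0)\|_{X_\infty\to X_\infty}\preceq R^{-1}.\tag{6.3}$$
Take $\|v_0\|_{X_\infty}=\|\phi_1\|_{X_1}=1$, and put $v=\Pi U''(t,t_0)v_0$ and $\phi=\Pi U'(t,t_1)\phi_1$. We must bound $\int_I\langle V_{>M}v,\phi\rangle dt$. Apply (5.2) with $r=1$. By Lemma 7,
$$\|v^\sharp\|_{\ell^\infty L^2}+\|v^\sharp\|_\infty+\|\phi^\sharp\|_{\ell^1L^2}\preceq1.$$
The splitting $u=u^0+w$ gives $u^\sharp\le h_0+h_1$, with both parts supported in $|k|\le10RL$. By (3.2), (B3) and (B4),
$$h_0\preceq R^{-3/2},\qquad h_1\preceq\Theta R^{-3/2},\qquad\|h_1(y,\cdot)\|_2\preceq\lambda^{-1/3}.$$
By (5.3), $\|h_0\|_{\mathcal Y}\preceq1$ and $\|h_1\|_{\mathcal Y}\preceq\lambda^{-1/8}$. Also $\mathcal M_Nv^\sharp\preceq\min(1,R/N)^{3/2}$. By Lemma 8 and (6.1), the terms containing $h_1$ contribute $\preceq R^{-1}\lambda^{-1/8}D^3\le R^{-1}$.

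For the term with two factors $h_0$, use
$$\int_{|k_1|\le10RL}\langle n\cdot(k_1-k)\rangle^{-1}dk_1\preceq R^2/|n|.$$
After integration in $N$, this term pairs $\phi^\sharp$ with the convolution in $k$ of $v^\sharp$ against a kernel
$$\preceq R^{-1}|n|^{-1}\langle n\rangle^{-2}1_{|n|\le20RL}.$$
That kernel has $L^1$ norm $\preceq R^{-1}$. This proves (6.3).

**Step 2: interpolation.** By (6.2) and (6.3), $\|U''-U'\|_{X_\infty\to X_\infty}\preceq1$ on intervals of length at most $L^{-C}$, for a suitable absolute $C$. On the same intervals, Lemma 5 gives $\|U''-U'\|_{X_2\to X_2}\preceq M^{-1/22}$. Interpolating,
$$\|U''-U'\|_{X_q\to X_q}\preceq M^{-1/(11q)}.$$
There are $\preceq1$ such intervals in $[0,T']$. By the choice of $L$, a second use of (6.2) gives $\|U''(t,0)\|_{X_q\to X_q}\preceq1$ for all $t\le T'$.

By (H3), $\|u(0)\|_{X_\infty}\lesssim D^3R^{-3/2}$. Hence
$$\|\mathcal Tu(t)\|_\infty\preceq\|u(0)\|_2^{2/q}\|u(0)\|_{X_\infty}^{1-2/q}\lesssim R^{6/q}D^3R^{-3/2}\le\Theta^{19/20}R^{-3/2}.$$
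**This improves (B3).**

## 7. The exceptional set

Let $F(t,x,\xi)=R^3|\mathcal T_\lambda u(t,Rx,R\xi)|^2$. The operator $\mathcal T_\lambda\mathcal T^*$ is a contraction with kernel (2.1). So (B3) gives $F\le\lambda^C$ and
$$\int_{B(y,L^2)\times B(k,N)}|\mathcal T_\lambda u|^2\preceq\Theta^2N^3R^{-3}\qquad(N\ge\lambda).\tag{7.1}$$
In the rest of this section, norms and measures are macroscopic, on $[0,T']\times\mathbb R^3$.

**Lemma 9.** *Let $\varphi=1$, or let $\varphi(\xi)$ be supported in $|\xi|\le3L$ with $\|\varphi\|_{C^1}\le\lambda^C$. Then $F_\varphi=\int F\varphi\,d\xi$ satisfies*
$$\sup_{|h|\le s}\|F_\varphi(t,x+h)-F_\varphi(t,x)\|_{L^2_{t,x}}\le\lambda^Cs^{1/80}\qquad(R^{-1}\le s\le1).$$

*Proof.* By Lemma 6, the case $\varphi=1$ reduces to the other case. Cut $[0,T']$ at the points $t_j=j\tau$. On $[t_j,t_{j+1})$ put $\tilde u=U(t,t_j)u(t_j)$, and define $\tilde F$ from $\tilde u$ as above.

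Lemma 5 gives $\|F-\tilde F\|_{L^1}\preceq\tau^{1/4}$, and (3.2) gives $\tilde F\le\lambda^C$. In the moving frame (3.1), the derivative of $|\mathcal T_\lambda\tilde u|$ along $\Phi$ is at most
$$\|\mathcal T\tilde u\|_\infty\big\|\mathcal T(-\tfrac12\Delta+\tilde V)g_\lambda\big\|_1\le\lambda^CR^{-3/2}.$$
Thus, on each interval,
$$|(\partial_t+\xi\cdot\nabla_x+E_0\cdot\nabla_\xi)\tilde F|\le\lambda^C\tilde F^{1/2}.$$

Choose a time cutoff $\zeta$ that vanishes near the cut points and near $T'$, equals $1$ off a set of measure $O(\tau)$, and satisfies $|\zeta'|\lesssim\tau^{-2}$. Apply the DiPerna–Lions estimate to $\zeta\varphi\tilde F$, split into unit balls in $\xi$. The quantity in the lemma is then at most $\lambda^C(\tau^{1/8}+\tau^{-2}s^{1/4})$. Take $\tau=s^{1/10}$. ∎

By Plancherel, the part of $F_1(x)=(g_\lambda^2*\rho)(Rx)$ at frequencies above $\kappa\in[1,R]$ has $L^2_{t,x}$ norm at most $\lambda^C\kappa^{-1/80}$.

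Put $Y(t,y)=\|1_{|k|\le RL}\mathcal T_\lambda u(t,y,\cdot)\|_{\mathcal Y}^2$. Everywhere we have $Y+|V_{<\lambda}|\le\lambda^C$.

**Lemma 10.** *Outside a set $\mathcal E_1$ of measure at most $\lambda^CR^{-1/40}$,*
$$|V_{<\lambda}(t,Rx)|\preceq\lambda^{-2},\qquad Y(t,Rx)\preceq\Theta^2.$$

*Proof.* By (2.3), $V_{<\lambda}=4\pi\sigma\big(m_1(p)(g_\lambda^2*\rho)+m_2(p)\rho\big)$, where
$$m_1=\frac{1-\chi(L\zeta)}{|\zeta|^2},\qquad m_2=\chi(L\zeta)\frac{e^{-|\zeta|^2/4\lambda^2}-1}{|\zeta|^2}.$$
The second term is $\preceq\lambda^{-2}$ everywhere. The first involves only macroscopic frequencies above $R/L$, so its $L^2_{t,x}$ norm is at most $\lambda^CR^{-1/80}$. Chebyshev's inequality gives the first claim.

Next, $Y=\sup_l\int_{|\xi|\le L}F/\operatorname{dist}(\xi,l)\,d\xi$. Choose $\vartheta=\lambda^{-C}$ with $\vartheta F\le1$. The region $\operatorname{dist}(\xi,l)\le\vartheta$ contributes $\preceq1$. Take a smooth partition of unity $\varphi_j$ at scale $\vartheta$, with centres $\xi_j$. The remaining region contributes
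$$\lesssim\sum_j\frac{F_{\varphi_j}}{\vartheta+\operatorname{dist}(\xi_j,l)}.$$
By (7.1), the average of $F_{\varphi_j}$ over any spatial ball of radius $1/R$ is $\preceq\Theta^2\vartheta^3$. By Lemma 9 with $s=1/R$, the same bound holds pointwise, for all $j$, outside a set of the stated measure. Sum over $j$. ∎

Define $\mathfrak b(t,x)=R^3|\mathcal E_1(t)\cap B(x,L^2/R)|$. Then $\mathfrak b\preceq1$ and $\|\mathfrak b\|_1\preceq|\mathcal E_1|$. So $\mathcal E_2=\{\mathfrak b>R^{-1/100}\}$ has measure at most $R^{-1/100}$.

Finally, let $G=E_0-E$ and $\kappa=R^{b/2}$. By (4.3), $\chi(p/\kappa)G$ has Lipschitz constant $O(R^{-b/2})$. The matrices $\nabla E_0$ and $\nabla E$ are obtained from $F_1$ and $\rho_f$ by bounded Fourier multipliers, and $\rho_f$ is Lipschitz and integrable. Hence $G'=(1-\chi(p/\kappa))G$ satisfies $\|\nabla G'\|_{L^2_{t,x}}\le\lambda^CR^{-b/160}$.

Let $g$ be the spatial maximal function of $|\nabla G'|$. Then
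$$|G'(x)-G'(x')|\lesssim(g(x)+g(x'))|x-x'|.$$
Put $\mathcal E=\mathcal E_2\cup\{g>R^{-b/400}\}$ and $\theta=R^{-b/500}$. The maximal theorem and Chebyshev's inequality give
$$|\mathcal E|\le\theta,\qquad\|G\|_\infty\le\theta,\qquad|G(t,x)-G(t,x')|\le\theta|x-x'|\quad\text{if }(t,x),(t,x')\notin\mathcal E.\tag{7.2}$$

## 8. Most rays through each point avoid the exceptional set

**Lemma 11.** *Fix $(t,x)$. Let $X(s,\xi)$ be the trajectory of $E_0$ that passes through $x$ at time $t$ with velocity $\xi$. Then, uniformly in $(t,x)$,*
$$\int_{|\xi|\le L}\big|\{s\in[0,t]:(s,X(s,\xi))\in\mathcal E\}\big|\,d\xi\preceq\theta^{1/10}.$$

*Proof.* Reverse time so that the rays leave $x$ at $s=0$. It suffices to bound the average over a velocity cube $\mathcal P$ of side $e_0=\theta^{1/10}$. Let $\mathsf A(s)$ be the symmetric matrix $\nabla E$ along the $E$-trajectory whose initial velocity is the centre of $\mathcal P$. Let $\ddot J=\mathsf AJ$, with $J(0)=0$ and $\dot J(0)=I$.

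*Conjugate times.* We claim that there are $0=s_0<\dots<s_n=t$, with $n\lesssim1$, such that
$$|J(s)v|\gtrsim\min(s-s_j,\,s_{j+1}-s)\,|v|\qquad(s_j\le s\le s_{j+1}).\tag{8.1}$$
Since $J^T\dot J$ is symmetric, $|(\dot J+iJ)v|^2=|\dot Jv|^2+|Jv|^2\gtrsim|v|^2$. So the cubic polynomial $\det(\dot J+\mu J)$ has modulus $\gtrsim1$ at some $\mu\in\{0,1,2,3\}$. This lower bound persists on a time interval of fixed length.

On such an interval, $S=J(\dot J+\mu J)^{-1}$ is symmetric and satisfies $\dot S=(I-\mu S)^2-S\mathsf AS$. Each ordered eigenvalue of $S$ is Lipschitz, and it increases at rate at least $\frac12$ while it is near $0$. So it vanishes at most once. Taking the $s_j$ to be these zeros and the interval endpoints proves (8.1).

*Comparison of two rays.* Let $\mathsf t(s,\xi)$ be the time that the ray $\xi$ spends in $\mathcal E$ up to time $s$. For $\xi,\xi'\in\mathcal P$ put $\delta=X(\cdot,\xi)-X(\cdot,\xi')$. Both rays stay within $O(e_0)$ of the reference trajectory. So (7.2) and (2.2) give
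$$|\ddot\delta-\mathsf A\delta|\lesssim\big(e_0+\nu^2\partial_s\mathsf t(s,\xi)+\nu^2\partial_s\mathsf t(s,\xi')\big)|\delta|.$$
We have $|\delta|\lesssim e^{C\nu}|\xi-\xi'|$, and the Green function of $\partial_s^2-\mathsf A$ is $O(s-s')$. Consequently
$$|\delta(s)-J(s)(\xi-\xi')|\le\Lambda\Big(e_0+\int_0^s\big(\mathsf t(s',\xi)+\mathsf t(s',\xi')\big)ds'\Big)|\xi-\xi'|.\tag{8.2}$$

*Induction.* Put $e_j=\Lambda^{6j}e_0$ and $\mathcal G_j=\{\xi\in\mathcal P:\mathsf t(s_j,\xi)\le e_j\}$, so that $\mathcal G_0=\mathcal P$. Let
$$I_j=[s_j+\Lambda^2e_j,\;s_{j+1}-\Lambda^5e_j],\qquad\mathcal G(s)=\{\xi\in\mathcal G_j:\mathsf t(s,\xi)\le\Lambda^3e_j\}.$$
If $I_j$ is empty, then $\mathcal G_j\subset\mathcal G_{j+1}$. Otherwise, let $s\in I_j$ and $\xi,\xi'\in\mathcal G(s)$. The coefficient on the right of (8.2) is $\lesssim\Lambda e_j+\Lambda^4e_j(s-s_j)$. This is $o(1)$ times the minimum in (8.1). So $|\delta(s)|\ge e_0|\xi-\xi'|$, and therefore
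$$\int_{I_j}\big|\{\xi\in\mathcal G(s):(s,X(s,\xi))\in\mathcal E\}\big|\,ds\le e_0^{-3}|\mathcal E|\le e_0^7.$$

A ray in $\mathcal G_j\setminus\mathcal G_{j+1}$ has $\mathsf t\le2\Lambda^2e_j$ at the start of $I_j$ and $\mathsf t>\Lambda^3e_j$ at its end. So it is counted in this integral for a time at least $e_0$. Thus $|\mathcal G_j\setminus\mathcal G_{j+1}|\le e_0^6=e_0^3|\mathcal P|$. The average of $\mathsf t(t,\cdot)$ over $\mathcal P$ is therefore at most $e_n+nTe_0^3\preceq e_0$. ∎

## 9. End of the proof of Theorem 1

Fix $t$, $x$ and $|\xi|\le L$, and put $z=(Rx,R\xi)$. Let $(y(s),k(s))=\Phi(s,t)z$. Let $\phi(s)$ be the image under $U(s,t)$ of the unit Gaussian centred at $z$. Duhamel's formula gives
$$|\mathcal Tw(t,z)|\lesssim\Big|\int_0^t\langle(V_{<\lambda}+V_{>\lambda})u,\phi\rangle\,ds\Big|.$$
By Lemma 3(a), $|\mathcal T\phi(s,z')|\lesssim_m\Lambda\langle z'-(y(s),k(s))\rangle^{-m}$. Write $B_s=B(y(s),L^2)$. We omit negligible errors below.

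**The part $V_{<\lambda}$.** By (2.4), $\mathcal T(V_{<\lambda}\phi)$ is concentrated on a set of volume $\preceq\lambda^3$. So (B3) gives
$$|\langle V_{<\lambda}u,\phi\rangle|\preceq\Theta R^{-3/2}\lambda^{3/2}\|V_{<\lambda}(s)\|_{L^2(B_s)}.\tag{9.1}$$

**The part $V_{>\lambda}$.** Divide $[0,t]$ into $\lceil\lambda Rt\rceil$ equal intervals $I$. On each of them apply (5.2) with $r=N_0=\lambda$.

By Lemma 7 and (2.1), $\phi^\sharp\preceq\lambda^{-3/2}$. Moreover, $\phi^\sharp$ is concentrated on $B'\times B''$, where $B'$ and $B''$ are balls about the trajectory of radii $O(L)$ and $O(\lambda L)$. Lemma 7, Minkowski's inequality and (7.1) give, for every $k$,
$$\|\mathcal M_Nu^\sharp(\cdot,k)\|_{L^2(B')}\preceq\Theta R^{-3/2}\min(1,R/N)^{3/2}.$$
Lemma 7 and the translation invariance of $\mathcal Y$ give
$$\big\|\,\|u^\sharp(y,\cdot)\|_{\mathcal Y}^2\big\|_{L^2(B')}\preceq\operatorname{avg}_I\|Y(s)\|_{L^2(B_s)}.$$
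Now apply Lemma 8 and Cauchy–Schwarz in $y$, and integrate in $k\in B''$ and in $N$. The result is
$$\Big|\int_I\langle V_{>\lambda}u,\phi\rangle ds\Big|\preceq\frac1{\lambda R}\,\lambda^{-1/2}\,\Theta R^{-3/2}\operatorname{avg}_I\|Y(s)\|_{L^2(B_s)}.\tag{9.2}$$

**Conclusion.** Insert Lemma 10 into (9.1) and (9.2), and sum over the intervals. We obtain
$$R^3|\mathcal Tw(t,z)|^2\preceq\Theta^6\lambda^{-1}+\lambda^C\int_0^t\mathfrak b(s,X(s,\xi))\,ds.$$
Off $\mathcal E$ we have $\mathfrak b\le R^{-1/100}$. Integrate over $|\xi|\le L$ and apply Lemma 11.

The range $|\xi|>L$ is negligible. For $u$ this is Lemma 6, and for $u^0$ it follows from (H1), (2.2) and Lemma 3(a). Hence, for every $y$,
$$(g_1^2*|w|^2)(t,y)\preceq\Theta^6\lambda^{-1}+\lambda^CR^{-b/5000}\lesssim\lambda^{-7/10}.$$
Since $7/10>2/3$, **this improves (B4).**

All four bounds have been improved, so they hold on $[0,T]$. Theorem 1 now follows from (4.3). ∎

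## 10. Proof of Theorem 2

We superpose about $1/\varepsilon$ clumps of width $\varepsilon$. Each clump changes its own momentum distribution in a time of order $\varepsilon$.

**One clump.** Let $u$ solve $i\partial_tu=-\frac12\Delta u+\sigma(|y|^{-1}*|u|^2)u$ with $u(0)=\delta a$. Here $a$ is the normalized Gaussian whose free evolution has position variance $\frac12(1+t^2)$ in $y_1$, and $\frac12(1+(t-1)^2)$ in each of $y_2,y_3$.

By [HN], $\||y|^{-2}*|u|^2\|_\infty\lesssim\delta^2\langle t\rangle^{-2}$. So (3.4) gives $\sup_{t\in\mathbb R}\|u\|_{H^m}\lesssim_m\delta$, and
$$\tfrac d{dt}\|\partial_1u\|^2=-2\int\partial_1V\,\operatorname{Im}(\bar u\,\partial_1u)=O(\delta^4\langle t\rangle^{-2}).$$
As $\delta\to0$, $\delta^{-1}u$ tends to the free solution in $H^1$, locally in time. The first component of the free current is $ty_1/(1+t^2)$ times the free density. Hence
$$\delta^{-4}\tfrac d{dt}\|\partial_1u\|^2\longrightarrow\sigma t\;\mathbb E\,\frac{G_1^2}{\big((1+t^2)G_1^2+(1+(t-1)^2)(G_2^2+G_3^2)\big)^{3/2}},$$
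where the $G_i$ are independent standard normal variables.

For $t>0$, the values at $t$ and $-t$ sum to a number of sign $\sigma$. By dominated convergence, we can therefore fix $\delta$ so small that $\|\partial_1u(t)\|^2$ has different limits as $t\to\pm\infty$.

Put $\mu_t=\delta^{-2}|\hat u(t)|^2$. These probability densities have mean zero, and their moments of every order are bounded in $t$.

**Placing the clumps.** Fix a probability density $f_*\in C_c^\infty(\mathbb R^6)$, and let $\varepsilon=(n\delta^2)^{-1}$. Choose $n$ points $(x_j,v_j)$ in a fixed compact set, with the $x_j$ separated by $cn^{-1/3}$ and the empirical measure within $O(n^{-1/10})$ of $f_*$. To do this, assign to each phase-space cube of side $n^{-1/10}$ its rounded share of the points. Then place the $x_j$ at distinct sites of a lattice of mesh $cn^{-1/3}$.

The points $y_j=x_j/\varepsilon$ are separated by $cn^{2/3}$. Hence
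$$\sum_{i\ne j}|y_i-y_j|^{-1}\lesssim1,\qquad\sum_{i\ne j}|y_i-y_j|^{-2}\lesssim n^{-1}.$$

**Superposition.** Fix $K$; constants in this step may depend on it. Let $c_j=\sigma\delta^2\sum_{i\ne j}|y_i-y_j|^{-1}$ and
$$v^a(t,y)=\sum_je^{i(v_j\cdot y-t|v_j|^2/2-tc_j)}\,u(t,y-y_j-tv_j),\qquad|t|\le K.$$
The function $u(t)$ is bounded in $\mathcal S$ on $[-K,K]$, so overlaps between clumps are $O(n^{-\infty})$. Near clump $j$, the potential of the other clumps is $c_j+O(n^{-1}\langle y-y_j\rangle)$. Hence $v^a$ solves the equation with an $L^2$ residual $O(n^{-1/2})$. Also, $|y|^{-1}*|v^a|^2$ and $|y|^{-2}*|v^a|^2$ are bounded uniformly in $n$.

Let $v$ be the exact solution whose value at $-K$ is $v^a(-K)$, normalized to mass $1/\varepsilon$. Put $e=v-v^a$. The energy estimate and Cauchy–Schwarz give
$$\tfrac d{dt}\|e\|^2\lesssim\big\||y|^{-1}*|v^a|^2\big\|_\infty\|e\|^2+\big\||y|^{-2}*|v^a|^2\big\|_\infty^{1/2}\|e\|^3+n^{-1/2}\|e\|.$$
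So $\|e\|\lesssim n^{-1/2}$.

As long as $\|\nabla e\|\le1$, Hardy's inequality bounds $|y|^{-2}*|v|^2$. Then (3.4) gives $\|v\|_{H^m}\lesssim n^{1/2}$ for all $m$. Interpolation closes this continuity argument and yields
$$\|e(t)\|_{H^m}\lesssim_{m,\gamma}n^{-1/2+\gamma}\qquad(|t|\le K,\ \gamma>0).\tag{10.1}$$

**Two families.** The functions
$$\psi^\pm(t,x)=\varepsilon^{-1}v(\pm K+t/\varepsilon,\;x/\varepsilon)$$
are normalized solutions of (SP) satisfying (H1). By (10.1), their initial Husimi functions converge at a polynomial rate to $f^\pm=f_**_\xi\mu_{\pm K}$. For large $K$, the two limits have different moments $\int\xi_1^2f^\pm$.

*For (b),* fix such a $K$. A phase-space ball of radius $s=\varepsilon^\kappa$ meets $O(ns^3)$ clumps. Each of them puts mass $O(n^{-1}s^3\langle\xi\rangle^{-4})$ in the ball. By (10.1), the error $e$ contributes at most
$$C\varepsilon\|e\|_{H^2}^2\langle\xi\rangle^{-4}\lesssim s^6\langle\xi\rangle^{-4},$$
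since $\kappa<1/3$. So both families satisfy (b).

*For (a),* choose $K_l\to\infty$ such that $\mu_{\pm K_l}\to\mu^\pm$ weakly, and take instead $f^\pm=f_**_\xi\mu^\pm$. These are distinct Schwartz densities. For fixed $l$, all velocity moments of $Q[\psi^\pm(0)]$ converge as $n\to\infty$ to those of $f_**_\xi\mu_{\pm K_l}$. By the separation of the clumps and (10.1),
$$\iint\frac{|\psi^\pm(0,x)|^2|\psi^\pm(0,x')|^2}{|x-x'|}\longrightarrow\iint\frac{\rho_{f_*}(x)\rho_{f_*}(x')}{|x-x'|}+\delta^{-2}\iint\frac{|u(\pm K_l,y)|^2|u(\pm K_l,y')|^2}{|y-y'|}.$$
The last term tends to $0$ as $l\to\infty$, by the decay of $u$. Choose $n=n_l$ growing fast enough. Then both families satisfy (H1) and (a), and $K_l\varepsilon\to0$.

In both cases $\psi^+(t)=\psi^-(t+2K\varepsilon)$, and the time shift tends to zero. Along a subsequence, the two Husimi functions therefore have the same limit in $\mathcal D'((0,\infty)\times\mathbb R^6)$. Since $f^+\ne f^-$, at most one of them is the initial trace of this limit. The other family proves Theorem 2. ∎
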